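\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reach}{\rightsquigarrow}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{One localized actuator controls the\\ incompressible Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

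\begin{document}
\maketitle

\begin{abstract}
We prove that the incompressible Navier--Stokes system on the two- or three-dimensional torus is globally approximately controllable in any time by a force $\gamma(t)\vartheta(x)$. The only control is the scalar function $\gamma$. The profile $\vartheta$ is divergence-free, is supported in an arbitrary open set, and depends on nothing but that set. Any finite-dimensional projection of the target can be attained exactly. Thus Agrachev's problem on localized degenerate forcing has a positive answer with a control space of dimension one. In two dimensions, $\vartheta$ is an explicit sum of three smooth vortices and also controls the Euler system. In three dimensions, $\vartheta$ is of class $C^{1,\alpha}$ for all $\alpha<1$ and smooth away from one point.
\end{abstract}

\noindent\textbf{Keywords:} approximate controllability, single-input systems, localized controls, Navier--Stokes equations, return method, Reynolds stress

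\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A device that stirs a fluid occupies a small region and has a fixed shape. Its operator can only vary the intensity. How many such devices are needed to bring the fluid, in a prescribed time, from any state to the vicinity of any other? We show that on the flat torus $\T^d=\R^d/2\pi\Z^d$, $d\in\{2,3\}$, one is enough. It can be as small as desired, and the same device serves for all viscosities, control times, external forces, and states.

\subsection{The controllability problem}

Let the velocity $u$ and the pressure $p$ satisfy, in $\T^d\times(0,T)$,
\begin{equation}\label{eq:NS}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f+\xi,\qquad \dv u=0,\qquad u(0)=u_0 .
\end{equation}
The force $f$ is given. The control has the form
\begin{equation}\label{eq:control}
\xi(x,t)=\gamma_1(t)\vartheta_1(x)+\dots+\gamma_N(t)\vartheta_N(x),
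\end{equation}
where the profiles $\vartheta_l$ are fixed and supported in a nonempty open set $\omega\subset\T^d$. Agrachev \cite[Section 7]{Ag} asked whether such forces can make \eqref{eq:NS} approximately controllable, or controllable in finite-dimensional projections.

For $d=2$, Nersesyan and Rissel \cite{NR} obtained approximate controllability with eight localized profiles, four of which move in time, and four independent coefficients. Buffe, Duca, and Parada \cite{BDP} recently obtained approximate controllability by forces \eqref{eq:control}, with $N=8$ for $d=2$ and $N=24$ for $d=3$. Related problems have been solved with two profiles, see Section \ref{sec:lit}.

The case $N=1$ has difficulties of its own. The linearization at rest is not controllable, because the Stokes eigenvalues are multiple. The usual way of gaining directions from the nonlinearity also stops at once: fast oscillations of $\gamma$ produce the Leray projection of $-(\vartheta\cdot\nabla)\vartheta$ with one sign only, and there is no second profile to compensate for it.

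One constraint is unavoidable. Denoting by $[u]$ the average of $u$ over $\T^d$, we have
\begin{equation}\label{eq:mean}
\frac{d}{dt}[u]=[f]+\sum_{l=1}^N\gamma_l[\vartheta_l].
\end{equation}
Divergence-free profiles supported in a small ball have zero average, so they do not act on $[u]$. To control $[u]$ as well, as is done in \cite{NR}, one needs $N\ge d$.

\subsection{Notations}

For $m\in\R$, let $V^m$ be the space of divergence-free fields in $H^m(\T^d;\R^d)$, with the norm $\|u\|_m^2=\sum_j(1+|j|^2)^m|\hat u(j)|^2$, where $\hat u(0)=[u]$. The Fr\'echet space of smooth divergence-free fields is $V^\infty$, and a subscript $0$ indicates zero average. We write $D(x,r)$ for an open ball, always of radius $r<\pi$, and $x^\perp=(-x_2,x_1)$. The Leray projection $P$ leaves constant fields unchanged. We set
\[
A=-\Delta,\qquad B(u)=P\dv(u\otimes u),\qquad L_uv=P\dv(u\otimes v+v\otimes u).
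\]
After replacing $f$ and $\xi$ by their Leray projections, \eqref{eq:NS} reads
\begin{equation}\label{eq:P}
\partial_tu+\nu Au+B(u)=f+\xi .
\end{equation}
We extend $f$ by zero for $t>T$. A field $\theta\in V^\infty$ is \emph{stationary} if $B(\theta)=0$. If $u$ and $v$ have disjoint supports, then $L_uv=0$. In particular, sums of stationary fields with disjoint supports are stationary.

For smooth divergence-free $\bar u$, we denote by $\Phi_{\bar u}(t)$ the map $v(0)\mapsto v(t)$ for the linearized Euler equation $\partial_tv+L_{\bar u}v=0$. By the standard estimate $|\langle L_{\bar u}v,v\rangle_m|\le C\|v\|_m^2$, it is an isomorphism of every $V^m$, strongly continuous in $t$. It preserves averages. If $\bar u=\eta$ does not depend on time, then $\Phi_{\bar u}(t)=e^{-tL_\eta}$.

A pair $(\nu,k)\in[0,\infty)\times\mathbb N$ is \emph{admissible} if $\nu>0$ and $k\ge2$, or if $d=2$, $\nu=0$, and $k\ge3$. For $\nu>0$, a solution on $[0,T]$ means a strong one, in $C([0,T];V^1)\cap L^2(0,T;V^2)$. For $\nu=0$, it means a solution in $C([0,T];V^k)$. Solutions in these classes are unique.

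\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and let $\omega\subset\T^d$ be open and nonempty. There is a divergence-free field $\vartheta$, of zero average and with compact support in $\omega$, that has the following property. Let $(\nu,k)$ be admissible, $T>0$, $f\in L^2(0,T;H^k(\T^d;\R^d))$, and let $u_0,u_1\in V^k$ satisfy
\begin{equation}\label{eq:compat}
[u_1]=[u_0]+\int_0^T[f(t)]\,dt .
\end{equation}
Then, for any $\eps>0$ and any bounded linear map $\Pi\colon V^k\to\R^n$, there is $\gamma\in C_c^\infty(0,T)$ such that the solution of \eqref{eq:NS} with $\xi=\gamma(t)\vartheta(x)$ exists on $[0,T]$ and satisfies
\begin{equation}\label{eq:goal}
\|u(T)-u_1\|_k<\eps,\qquad \Pi u(T)=\Pi u_1 .
\end{equation}
If $d=2$, then $\vartheta$ is the smooth field \eqref{eq:theta}. If $d=3$, then $\vartheta\in C^{1,\alpha}$ for every $\alpha<1$, and $\vartheta$ is smooth away from one point.
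\end{theorem}

Condition \eqref{eq:compat} is necessary by \eqref{eq:mean}. The second theorem concerns the setting of \cite{NR}, where the average is also controlled, and determines the least number of profiles there.

\begin{theorem}\label{thm:two}
Let $\Omega\subset\T^2$ be a subdomain containing two smooth cuts whose union has simply connected complement. There are $\vartheta_1,\vartheta_2\in C_c^\infty(\Omega;\R^2)$ such that the conclusion of Theorem \ref{thm:main} holds without \eqref{eq:compat} for controls \eqref{eq:control} with $N=2$ and $\gamma_1,\gamma_2\in C_c^\infty(0,T)$. No single profile has this property.
\end{theorem}

\begin{remark}
If $d=2$ and $\nu>0$, parabolic smoothing allows $u_0\in V^0$ in both theorems, and by density one can approximate any target in $V^r$, $r\le k$, in the norm of $V^r$. Hence Theorem \ref{thm:two} covers all the data in \cite[Theorem 1.1]{NR}. For arbitrary $\omega$ and $d\in\{2,3\}$, condition \eqref{eq:compat} can be dropped with $N=d+1$. Indeed, add to $\vartheta$ any $d$ smooth profiles in $\omega$ with independent averages, and adjust $[u]$ by a short initial pulse (Lemma \ref{lem:scaling} with $\bar u=0$).
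\end{remark}

\subsection{Methodology}

In both dimensions, the single profile is used to imitate the forces $P\dv R$, where $R$ is a symmetric stress supported in a small ball. An analyticity argument for the linearized Euler equation shows that these forces act on the whole torus. The imitation rests on two different mechanisms.
\begin{itemize}
\item For $d=2$, the profile is the initial state of a time-periodic Euler flow, in which two small vortices orbit inside a large one. One pulse creates this flow and another removes it a period later. This gives a trajectory for Coron's return method, and the linearization along it provides new directions with both signs. We then make two vortices barely overlap, which produces point stresses.
\item For $d=3$, the profile is an infinite sum of disjointly supported stationary flows, arranged in lattices with meshes $2\pi/n\to0$. Since the sum is stationary, it can be shaken with large amplitude and little effect. At a frequency of order $\nu n^2$, however, viscosity deforms the lattice of mesh $2\pi/n$, and this lattice exerts a Reynolds stress that we can prescribe. The frequency of $\gamma$ thus selects one of infinitely many stresses stored in $\vartheta$.
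\end{itemize}

\subsection{Related literature}\label{sec:lit}

Controllability by finitely many Fourier modes goes back to Agrachev and Sarychev \cite{AS05,AS06}, and to Shirikyan \cite{Sh06,Sh07} in three dimensions. We use their shift of the unknown by the primitive of the control, and the deduction of exact controllability in projections from a fixed point argument. Our treatment of small-time limits with parameters is a variant of the uniform saturation of Glatt-Holtz, Herzog, and Mattingly \cite{GHM}. The return method, together with the scaling in Lemma \ref{lem:scaling}, is due to Coron \cite{Co}; see \cite{CF} for closed surfaces and \cite{Ne,NR} for degenerate forces. Rissel \cite{Ri} treated the Boussinesq system with finite-dimensional localized forces.

Besides \cite{NR,BDP}, two recent works are closest to ours. In \cite{MHD}, the planar MHD system is approximately controlled by two localized controls in the velocity equation. Huang, Huang, Liu, and Zhuo \cite{HHLZ} stabilize the Navier--Stokes system semiglobally in a bounded three-dimensional domain with the optimal number of smooth localized actuators, provided that this number is at least two. One of their profiles is a stationary Euler flow, and they average the quadratic terms of a countable family of waves to show that a dual field is locally rigid. Related ideas appear in Sections \ref{sec:stress} and \ref{sec:3d} below. The scalar controls in \cite{LLWZ,HLZZ} are of another kind: they are functions of both space and time.

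Orbiting vortices are a known example of locally radial rotating flows, see \cite{EFR}, and \cite{CrF,EPT} for related gluing constructions. Compactly supported stationary flows in $\R^3$ were discovered by Gavrilov \cite{Ga}. The use of fast spatial oscillations to prescribe a Reynolds stress is familiar from convex integration \cite{DS}.

Some questions are not settled here. For $d=3$, we do not know whether the single profile can be $C^\infty$ everywhere, or whether one profile controls the Euler system. If the average is to be controlled from a small ball, we do not decide between $N=d$ and $N=d+1$.

\subsection{Organization of this article}

Sections \ref{sec:stress} and \ref{sec:2d} concern the linearized Euler equation. Section \ref{sec:scaled} transfers their results to the nonlinear system. The three-dimensional profile is built in Section \ref{sec:3d}, and the main theorems are proved in Section \ref{sec:proof}.

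\section{Linearized Euler with potential drift: localized stresses}\label{sec:stress}

For a ball $D\subset\T^d$, define
\[
\cS(D)=\{P\dv R:\ R\in C_c^\infty(D;\R^{d\times d}),\ R=R^\top\}\subset V_0^\infty .
\]
We show that the flows generated by some simple elements of $\cS(D)$ spread this space over all of $V_0^\infty$.

\subsection{Quadrupoles}

Write $D=D_4$, where $D_j=D(x_0,j\ell)$. Fix a radial function $\rho\in C_c^\infty(D(0,\ell))$ with $\int\rho\ne0$. The \emph{quadrupoles} of $D$ are the fields
\[
\eta_y=P\dv\big(\rho(\cdot-y)\,e_1\otimes e_1\big),\qquad y\in D_1 .
\]
Outside $D(y,\ell)$ we have $\eta_y=-\nabla h(\cdot-y)$, where $\Delta h=\partial_1^2\rho$ on $\T^d$. Hence $\eta_y$ is real analytic outside $\overline{D_2}$. Its vorticity matrix $W=\nabla\eta_y-(\nabla\eta_y)^\top$, where $(\nabla\eta)_{ij}=\partial_j\eta_i$, is supported in $D(y,\ell)\subset D_2$.

\begin{lemma}\label{lem:quad}
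Every quadrupole $\eta$ satisfies $\eta,A\eta,B(\eta)\in\cS(D)$. For each $x\notin D$, the vectors $\eta_y(x)$, $y\in D_1$, span $\R^d$.
\end{lemma}

\begin{proof}
The claims on $\eta=\eta_y$ and $A\eta$ are clear. We have $B(\eta)=P(W\eta)$, and $W\eta$ is supported in $D(y,\ell)$. The fields $\eta$ and $W\eta$ are invariant under the reflections of $\T^d$ in the hyperplanes $x_i=y_i$, so $(W\eta)_i$ is odd in $x_i-y_i$. It therefore has a primitive $R_{ii}\in C_c^\infty(D(y,\ell))$ with respect to $x_i$. Thus $W\eta=\dv R$ with $R$ diagonal.

Suppose that $c\cdot\eta_y(x)=0$ for all $y\in D_1$. Then $c\cdot\nabla h$ vanishes on an open subset of the connected set $\T^d\setminus\overline{D(0,\ell)}$, on which it is harmonic. So it is supported in $\overline{D(0,\ell)}$, and its Laplacian $(c\cdot\nabla)\partial_1^2\rho$ is orthogonal to all harmonic polynomials. Testing with $(x_1+ix_j)^3$ gives $c_1+ic_j=0$ for every $j\ge2$. Hence $c=0$.
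\end{proof}

\subsection{Propagation to the whole torus}

\begin{theorem}\label{thm:prop}
Let $\cF\subset V^\infty$ be a closed subspace that contains $\cS(D)$ and is invariant under $e^{sL_\eta}$ for all $s\in\R$ and all quadrupoles $\eta$ of $D$. Then $\cF\supset V_0^\infty$.
\end{theorem}

\begin{proof}
Let $\cF^\perp$ be the space of divergence-free distributions that annihilate $\cF$. By the Hahn--Banach theorem, it suffices to show that each $z\in\cF^\perp$ is constant. Put $\nabla^sz=\nabla z+(\nabla z)^\top$. Recall that $\nabla^sz=0$ on a ball if and only if $z$ is there a rigid field, that is, an affine field with antisymmetric gradient. Since $\cS(D)\subset\cF$, this holds on $D$ for every $z\in\cF^\perp$. Let $O$ be the largest connected open set containing $D$ on which $\nabla^sz=0$ for all $z\in\cF^\perp$. Periodic affine fields are constant, so we need to prove that $O=\T^d$.

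\paragraph{Step 1. The adjoint equation.}
Fix a quadrupole $\eta$, with flow $\phi_s$ and vorticity matrix $W$, and let $z\in\cF^\perp$. Then $z(s)=(e^{-sL_\eta})^*z$ belongs to $\cF^\perp$ and solves $\partial_sz=P((\nabla^sz)\eta)$. We have
\[
(\nabla^sz)\eta=\big((\eta\cdot\nabla)z-(z\cdot\nabla)\eta\big)+Wz+\nabla(z\cdot\eta).
\]
The first term is the Lie derivative of $z$ along $\eta$, and it is divergence-free. Denoting by $\phi^*$ the pullback of vector fields, we obtain
\begin{equation}\label{eq:duhamel}
z=\phi_{-s}^*z(s)-\int_0^s\phi_{-\sigma}^*P(Wz(\sigma))\,d\sigma .
\end{equation}
On $D$ we can write $z(\sigma)=\sum_ic_i(\sigma)K_i$, where $(K_i)$ is a basis of the rigid fields and the $c_i$ are continuous. Therefore $P(Wz(\sigma))=\sum_ic_i(\sigma)P(WK_i)$. Each field $P(WK_i)$ is harmonic outside $\overline{D_2}$.

\paragraph{Step 2. Invariance of $O$.}
Let $|s|\,\|\eta\|_{L^\infty}<\ell$. Trajectories starting outside $\overline{D_3}$ stay outside $\overline{D_2}$ for times $|\sigma|\le|s|$. So $\phi_{-\sigma}(x)$ is jointly analytic in such $\sigma$ and in $x\notin\overline{D_3}$, and the integral in \eqref{eq:duhamel} is analytic outside $\overline{D_3}$. Since $z(s)$ is analytic on $O$, it follows that $z$ is analytic on $\phi_s(O)\setminus\overline{D_3}$. It is also analytic on $D$, hence on all of $\phi_s(O)$. This set is connected and meets $D$, so $\nabla^sz=0$ on it. As $z$ was arbitrary, $\phi_s(O)\subset O$. By the group property, $\phi_s(O)=O$ for all $s\in\R$.

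\paragraph{Step 3. Conclusion.}
Let $x\notin O$. By Lemma \ref{lem:quad}, there are $d$ quadrupoles that are linearly independent at $x$. If $\phi^1,\dots,\phi^d$ are their flows, the points $\phi^1_{s_1}\circ\dots\circ\phi^d_{s_d}(x)$ fill a neighborhood of $x$. None of them lies in $O$, by Step 2. So $O$ is closed as well as open, and $O=\T^d$.
\end{proof}

\section{Linearized Euler with periodic drift: one planar profile}\label{sec:2d}

\subsection{Saturation property}

\begin{definition}\label{def:sat}
A closed subspace $\cF\subset V^\infty$ is \emph{saturated} if $\Phi_{\bar u}(t)^{-1}\cF\subset\cF$ for all $t\ge0$ whenever $\bar u\in C^\infty(\R;V^\infty)$ is periodic in time, $\bar u(0)\in\cF$, and $\partial_t\bar u+B(\bar u)$ is a time-independent element of $\cF$.
\end{definition}

We do not require $\bar u(t)\in\cF$ at intermediate times. Theorem \ref{thm:sat} will show that the directions in which the fluid can be moved instantly form a saturated subspace. The choice $\bar u=\pm\eta$ shows that, for saturated $\cF$,
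\begin{equation}\label{eq:inv}
\eta,B(\eta)\in\cF\quad\Longrightarrow\quad e^{sL_\eta}\cF\subset\cF\ \ (s\in\R),\qquad L_\eta\cF\subset\cF .
\end{equation}
The next lemma uses a time-dependent $\bar u$, in which a stationary flow $C$ carries another one.

\begin{lemma}\label{lem:carrier}
Let $C\in V^\infty$, and let $X\in C^\infty(\R;V^\infty)$ be $2\pi$-periodic, with
\[
B(C)=B(X(t))=0,\qquad X'+L_CX=0 .
\]
Let $\alpha\in\R$ be such that $X(t)$ and $X(t+\alpha)$ have disjoint supports for every $t$. If a saturated subspace $\cF$ contains $C+X(0)$, then it contains $X(\alpha)-X(0)$.
\end{lemma}

\begin{proof}
The field $\bar u=C+X$ is periodic and solves $\partial_t\bar u+B(\bar u)=0$. Direct substitution shows that
\[
X'(t),\qquad C+tX'(t),\qquad X(t+\alpha)
\]
solve $\partial_tv+L_{\bar u}v=0$. If $t\ge0$ and $t+\alpha\in2\pi\Z$, then
\[
C+X(0)=(C+tX'(t))-tX'(t)+X(t+\alpha).
\]
Therefore
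\[
\Phi_{\bar u}(t)^{-1}(C+X(0))=C-tX'(0)+X(\alpha)\in\cF .
\]
Two different values of $t$ give $X'(0)\in\cF$. Hence $C+X(\alpha)\in\cF$.
\end{proof}

\subsection{Radial vortices}

For the rest of this section, $d=2$. Fix $\chi\in C^\infty([0,\infty))$ that equals $1$ on $[0,1/2]$, is positive on $[0,1)$, and vanishes on $[1,\infty)$. The vortex with center $y$ and radius $r$ is
\[
U_{y,r}(x)=\chi(|x-y|/r)\,(x-y)^\perp .
\]
It is stationary, because radial fields are gradients. On its \emph{core} $D(y,r/2)$ it is a rigid rotation. If $U_{y,r}$ is supported in the core of $U_{a,r'}$, then
\begin{equation}\label{eq:orbit}
L_{U_{a,r'}}U_{y,r}=\big((y-a)^\perp\cdot\nabla\big)U_{y,r}.
\end{equation}
Indeed, $U_{a,r'}=(y-a)^\perp+(x-y)^\perp$ on the support of $U_{y,r}$, and the second summand contributes the gradient $-2\chi(|x-y|/r)(x-y)$. By \eqref{eq:orbit}, the group $e^{-sL_{U_{a,r'}}}$ moves the inner vortex around $a$ with unit angular velocity.

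\begin{lemma}\label{lem:lens}
If a saturated subspace $\cF$ contains $L_{U_{y,r}}U_{y',r}$ for all $y,y'\in D(x_*,2r)$, then $\cF\supset V_0^\infty$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$. For small $h>0$, put $U_\pm=U_{\pm(r-h)e,r}$ and
\[
M_h=U_+\otimes U_-+U_-\otimes U_+ .
\]
Let $c_h$ be the product of the cutoff factors of $U_+$ and $U_-$. It is nonnegative, not identically zero, and supported in $|x|^2\le2rh$. Thus
\[
M_h=c_h\big(-2r^2e^\perp\otimes e^\perp+O(\sqrt h)\big).
\]
For $\varphi\in C_c^\infty(D(x_*,r))$, the hypothesis gives $P\dv(\varphi*M_h)\in\cF$. Dividing by $\int c_h$ and letting $h\to0$, we find $P\dv(\varphi\,e^\perp\otimes e^\perp)\in\cF$. The matrices $e^\perp\otimes e^\perp$ span the symmetric matrices, so $\cS(D(x_*,r))\subset\cF$. By Lemma \ref{lem:quad} and \eqref{eq:inv}, Theorem \ref{thm:prop} applies.
\end{proof}

\subsection{The profiles}

Choose the origin and $\ell\in(0,1)$ so that $\overline{D(0,\ell)}\subset\omega$. Let
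\[
q(t)=\tfrac\ell4(\cos t,\sin t),\qquad r_1=\tfrac{\ell}{20},\qquad r_2=\tfrac{\ell}{1000},
\]
and define
\begin{equation}\label{eq:theta}
\vartheta=U_{0,\ell}+U_{q(0),r_1}+U_{q(\pi/3),r_2}.
\end{equation}

\begin{theorem}\label{thm:planar}
Let $\cF$ be a saturated subspace.
\begin{enumerate}
\item[(a)] If $\cF$ contains the field \eqref{eq:theta}, then $\cF\supset V_0^\infty$.
\item[(b)] If $\cF$ contains $e_1+U_{0,r}$ and $e_2$ for some $r\le1/2$, then $\cF=V^\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove (a) in Steps 1--3 and (b) in Step 4.

\paragraph{Step 1. Moving the two small vortices.}
Take $C=U_{0,\ell}$ and $X(t)=U_{q(t),r_1}+U_{q(t+\pi/3),r_2}$. By \eqref{eq:orbit}, $X'+L_CX=0$. Let $0\le h\le1/12$ and $\beta=2\pi/3+h$. The six vortices in $X(0)$, $X(\beta)$, and $X(\pi)$ are centered at the angles
\[
0,\ \ \tfrac\pi3;\qquad \tfrac{2\pi}3+h,\ \ \pi+h;\qquad \pi,\ \ \tfrac{4\pi}3 .
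\]
Put $a=q(\pi)$. The vortex $U_{q(\pi+h),r_2}$ is supported in the core of $U_{a,r_1}$, because $\ell/48+r_2<r_1/2$. Every other pair has disjoint supports, because its centers are at distance at least $\ell/4-\ell/48>2r_1$. By Lemma \ref{lem:carrier}, $\cF$ contains
\[
\eta=X(\pi)-X(0)\qquad\text{and}\qquad \zeta=X(\beta)-X(0).
\]
Moreover, $\eta$ is stationary.

\paragraph{Step 2. Moving the smallest vortex alone.}
Write $Y_y=U_{a+y,r_2}$. The operator $L_\eta$ annihilates $X(0)$ and $U_{q(\beta),r_1}$. By \eqref{eq:orbit},
\[
e^{-sL_\eta}\zeta=U_{q(\beta),r_1}-X(0)+Y_{y(s)},
\]
where $y(s)$ is the vector $q(\pi+h)-a$ rotated by the angle $s$. These fields lie in $\cF$, by \eqref{eq:inv}. As $h$ varies, $|y(s)|=\frac\ell2\sin\frac h2$ takes every value in $[0,\ell/50]$. Hence
\[
Y_y-Y_{y'}\in\cF\qquad\text{whenever } |y|=|y'|\le\ell/50 .
\]

\paragraph{Step 3. Overlapping two vortices.}
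Let $y,y'\in D(10r_2e_1,2r_2)$. By Step 2, $\cF$ contains $Y_y-Y_{y^\perp}$ and $Y_{y'}-Y_{-y'}$. Of these four vortices, only $Y_y$ and $Y_{y'}$ can overlap, since $10\sqrt2\,r_2-4r_2>2r_2$. So the first field is stationary, and \eqref{eq:inv} gives
\[
L_{Y_y}Y_{y'}=L_{Y_y-Y_{y^\perp}}(Y_{y'}-Y_{-y'})\in\cF .
\]
Lemma \ref{lem:lens} now proves (a).

\paragraph{Step 4. Proof of (b).}
Lemma \ref{lem:carrier} with $C=e_1$ and $X(t)=U_{te_1,r}$ gives $e_1+U_{\alpha e_1,r}\in\cF$ for $2r<\alpha<2\pi-2r$. By \eqref{eq:inv} with $\eta=e_2$, the space $\cF$ is invariant under translations in $x_2$. It therefore contains the stationary fields $U_{y,r}-U_{0,r}$ for $y\in D(\pi e_1,2r)$. For $y,y'$ in this disc,
\[
L_{U_{y,r}}U_{y',r}=L_{U_{y,r}-U_{0,r}}(U_{y',r}-U_{0,r})\in\cF .
\]
By Lemma \ref{lem:lens}, $\cF\supset V_0^\infty$. Then $\cF$ also contains $e_1$ and $e_2$.
\end{proof}

\section{Navier--Stokes driven by large controls in small time}\label{sec:scaled}

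\subsection{Well-posedness}

We use the following classical facts. See \cite{CoF,RRS} for $\nu>0$, \cite{Ka} for $\nu=0$, and \cite{Sh06,Ni} for the formulation with a shift $\zeta$.

\begin{lemma}\label{lem:wp}
Let $(\nu,k)$ be admissible and $\tau>0$.
\begin{enumerate}
\item[(a)] The set of $(v_0,g,\zeta)\in V^k\times L^2(0,\tau;V^k)\times L^\infty(0,\tau;V^{k+2})$ for which
\begin{equation}\label{eq:shift}
\partial_tv+\nu A(v+\zeta)+B(v+\zeta)=g,\qquad v(0)=v_0
\end{equation}
has a solution in $C([0,\tau];V^k)$ is open. On this set, the solution depends continuously on the data. For $\zeta=0$, the time of existence is bounded below in terms of the norms of $v_0$ and $g$.
\item[(b)] Let $\nu>0$. A strong solution $u$ of \eqref{eq:P} with right-hand side $g\in L^2(0,\tau;V^0)$ can be continued as long as its $L^4$ norm stays bounded. For $\tau'<\tau$, the norm $\|u(\tau)\|_{k+1}$ is bounded in terms of $\tau-\tau'$, $\|u\|_{C([\tau',\tau];L^4)}$, and $\|g\|_{L^2(\tau',\tau;V^k)}$, locally uniformly in $\nu>0$.
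\end{enumerate}
\end{lemma}

\subsection{Hydrodynamic scaling}

We state limits for convergent sequences of data. They are then uniform when the data range over a compact set.

\begin{lemma}\label{lem:scaling}
Let $(\nu,k)$ be admissible, $\bar u,h\in C^\infty([0,\tau];V^\infty)$, and $v_0\in V^k$. Let $v$ solve
\begin{equation}\label{eq:lin}
\partial_tv+L_{\bar u}v=h-\nu A\bar u,\qquad v(0)=v_0 .
\end{equation}
Suppose that $0<\delta_n\to0$, $0\le\nu_n\to\nu$, $v_{0,n}\to v_0$ in $V^k$, $h_n\to h$ in $C([0,\tau];V^k)$, and that $(f_n)$ is bounded in $L^2(0,1;V^k)$. Let $u_n$ solve
\[
\partial_tu_n+\nu_nAu_n+B(u_n)=f_n+\delta_n^{-2}\big(\partial_t\bar u+B(\bar u)\big)(t/\delta_n)+\delta_n^{-1}h_n(t/\delta_n)
\]
with $u_n(0)=\delta_n^{-1}\bar u(0)+v_{0,n}$. Then $u_n$ exists on $[0,\delta_n\tau]$ for large $n$, and
\[
u_n(\delta_n\tau)-\delta_n^{-1}\bar u(\tau)\to v(\tau)\quad\text{in }V^k .
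\]
\end{lemma}

\begin{proof}
Let $\tilde v$ solve \eqref{eq:lin} with a smooth initial state $\tilde v_0$ close to $v_0$. The remainder $r(t)=u_n(\delta_nt)-\delta_n^{-1}\bar u(t)-\tilde v(t)$ satisfies
\[
\partial_tr+\delta_n\nu_nAr+L_{\bar u+\delta_n\tilde v}\,r+\delta_nB(r)=e_n,
\]
where
\[
e_n=h_n-h-(\nu_n-\nu)A\bar u+\delta_nf_n(\delta_n\cdot)-\delta_n\big(\nu_nA\tilde v+B(\tilde v)\big)
\]
tends to zero in $L^1(0,\tau;V^k)$. We have
\[
|\langle B(r),r\rangle_k|\le C\|\nabla r\|_{L^\infty}\|r\|_k^2\le C\|\nabla r\|_{H^2}\|r\|_k^2 .
\]
For $k\ge3$, this is at most $C\|r\|_k^3$. For $k=2$, it is at most $\nu_n\|\nabla r\|_{H^2}^2+C\nu_n^{-1}\|r\|_2^4$, and the first term is absorbed by the dissipation. Thus, for large $n$ and as long as $\|r\|_k\le1$,
\[
\frac{d}{dt}\|r\|_k^2\le C\|r\|_k^2+2\|e_n\|_k\|r\|_k,
\]
with $C$ independent of $\tilde v_0$. If $\|v_0-\tilde v_0\|_k$ is small, Gr\"onwall's inequality shows that $r$ exists on $[0,\tau]$ for large $n$ and that $\limsup_n\|r(\tau)\|_k\le C\|v_0-\tilde v_0\|_k$. Now let $\tilde v_0\to v_0$.
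\end{proof}

\subsection{Directions of instantaneous motion}\label{sec:instant}

Let $\Lambda$ be a compact metric space of parameters. We denote by $\cC(\Lambda,\tau)$ the set of continuous maps $\Lambda\to C^\infty([0,\tau])$ whose values are supported in a common compact subset of $(0,\tau)$.

Fix an admissible pair $(\nu,k)$, a force $f\in L^2(0,\infty;V^k)$, and smooth profiles $\vartheta_1,\dots,\vartheta_N$. For $t_0,t_1\ge0$ and $u_0,u_1\in C(\Lambda;V^k)$, we write
\[
(t_0,u_0)\reach(t_1,u_1)
\]
if the following holds for every $\eps>0$. There are $\tau>0$ with $|t_0+\tau-t_1|<\eps$ and $\gamma_l\in\cC(\Lambda,\tau)$ such that, for each $\lambda$, the solution of \eqref{eq:P} with
\[
u(t_0)=u_0(\lambda),\qquad \xi=\sum_l\gamma_l(\lambda,t-t_0)P\vartheta_l
\]
exists on $[t_0,t_0+\tau]$ and satisfies $\|u(t_0+\tau)-u_1(\lambda)\|_k<\eps$.

This relation holds along uncontrolled solutions, and it is preserved under limits in $(t_1,u_1)$. It is also transitive. Indeed, by Lemma \ref{lem:wp}(a), the compactness of $\Lambda$, and the continuity of translations in $L^2$, a family of controls keeps its accuracy when the starting time and states are slightly changed. Define
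\[
\cF=\big\{\eta\in V^\infty:\ (t,u)\reach(t,u+a\eta)\ \text{ for all } t\ge0,\ u\in C(\Lambda;V^k),\ a\in C(\Lambda;\R)\big\}.
\]
By the above, $\cF$ is a closed subspace of $V^\infty$. We call the passage from $u$ to $u+a\eta$ a \emph{jump}.

\begin{theorem}\label{thm:sat}
The space $\cF$ contains $P\vartheta_1,\dots,P\vartheta_N$ and is saturated.
\end{theorem}

\begin{proof}
The first claim follows from Lemma \ref{lem:scaling} with $\bar u=0$ and $h=a(\lambda)\beta(t)P\vartheta_l$, where $\beta\in C_c^\infty(0,1)$ has integral one.

\paragraph{Step 1. Constant forces in $\cF$.}
Let $b\in\cF$. Suppose that the solutions of \eqref{eq:P} with $\xi=b$ issued from $u(t_0)\in C(\Lambda;V^k)$ exist on $[t_0,t_1]$. We claim that $(t_0,u(t_0))\reach(t_1,u(t_1))$.

Put $\zeta(t)=(t-t_0)b$. Then $v=u-\zeta$ solves the equation in \eqref{eq:shift} with $g=f$. Approximate $\zeta$ uniformly by step functions $\zeta_n$ with values in $\R b$ and $\zeta_n(t_0)=0$. By Lemma \ref{lem:wp}(a), the corresponding solutions $v_n$ converge to $v$, uniformly in $\lambda$. The function $v_n+\zeta_n$ consists of finitely many uncontrolled arcs separated by jumps. The claim follows by transitivity and passage to the limit.

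\paragraph{Step 2. Following a periodic flow forward and backward.}
Let $\bar u$ be as in Definition \ref{def:sat}, and put $b=\partial_t\bar u+B(\bar u)$. Let $\eta\in\cF$ and $t_*\ge0$, and choose a period $\tau>t_*$ of $\bar u$. The reversed flow $\check u(t)=-\bar u(\tau-t)$ also satisfies $\partial_t\check u+B(\check u)=b$. Starting from $(t,u)$, and with $\delta>0$ small, we do the following:
\begin{enumerate}
\item jump by $\delta^{-1}\bar u(0)$ and apply the force $\delta^{-2}b$ for the time $\delta t_*$;
\item jump by $a\eta$ and apply the same force for the time $\delta(\tau-t_*)$;
\item jump by $-2\delta^{-1}\bar u(0)$ and apply the same force for the time $\delta\tau$;
\item jump by $\delta^{-1}\bar u(0)$.
\end{enumerate}
Apply Lemma \ref{lem:scaling} with $h=0$, along $\bar u$ in the first two stages and along $\check u$ in the third. It shows that the solutions exist for small $\delta$. If $u^\delta$ is the final state, Step 1 gives $(t,u)\reach(t+2\delta\tau,u^\delta)$.

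To find the limit of $u^\delta$, let $\mathcal A$ be the affine map $v(0)\mapsto v(\tau)$ for $\partial_tv+L_{\bar u}v=-\nu A\bar u$. After the second stage, the state minus $\delta^{-1}\bar u(0)$ tends to
\[
\mathcal Au+a\,\Phi_{\bar u}(\tau)\Phi_{\bar u}(t_*)^{-1}\eta=\mathcal A\big(u+a\,\Phi_{\bar u}(t_*)^{-1}\eta\big).
\]
If $v$ solves the equation defining $\mathcal A$, then $v(\tau-\cdot)$ solves the same equation with $\check u$ in place of $\bar u$. So the third stage acts in the limit as $\mathcal A^{-1}$. Hence $u^\delta\to u+a\,\Phi_{\bar u}(t_*)^{-1}\eta$ uniformly on $\Lambda$, which proves that $\Phi_{\bar u}(t_*)^{-1}\eta\in\cF$.
\end{proof}

\section{Navier--Stokes driven by oscillating controls: one spatial profile}\label{sec:3d}

In this section, $d=3$ and $\nu>0$.

\subsection{A countable list of tasks}

For integers $k\ge2$ and $M\ge1$, let $\Lambda_{k,M}$ be the set of $\lambda=(\nu,f,u_0,u_1)$ with $u_0,u_1\in V^{k+1}$ and
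\[
M^{-1}\le\nu\le M,\qquad \|f\|_{L^2(0,1;V^k)},\ \|u_0\|_{k+1},\ \|u_1\|_{k+1}\le M,\qquad [u_0]=[u_1].
\]
With the weak topologies, this is a compact metrizable space. The states $u_0,u_1$ are continuous functions of $\lambda$ with values in $V^k$. We call $\Lambda=\Lambda_{k,M}$ a \emph{task}.

Let $0<\tau'<\tau<1/M$, and let $\xi\in C(\Lambda;L^2(0,\tau;V^0))$ vanish on $[\tau',\tau]$. We say that $\xi$ \emph{solves} the task if, for each $\lambda$, the solution $u_\lambda$ of \eqref{eq:P} with control $\xi(\lambda)$ and initial state $u_0$ exists on $[0,\tau]$ and satisfies $\|u_\lambda(\tau)-u_1\|_k<1/M$.

\begin{proposition}\label{prop:stress}
For every task $\Lambda$ and every ball $D$, there are $\tau$ and finitely many $c_j\in\cC(\Lambda,\tau)$ and $\zeta_j\in\cS(D)$ such that $\sum_jc_j\zeta_j$ solves the task.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the group generated by the operators $e^{sL_\eta}$, where $\eta$ is a quadrupole of $D$. By Theorem \ref{thm:prop}, the span of $\mathcal G\cS(D)$ is dense in $V_0^k$. The differences $u_1-u_0$ form a compact subset of $V_0^k$. Projecting them orthogonally onto a large finite-dimensional subspace of that span, we obtain $g_j\in\mathcal G$, $\zeta_j\in\cS(D)$, and $a_j\in C(\Lambda;\R)$ such that
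\[
\Big\|u_1-u_0-\sum_ja_j(\lambda)g_j\zeta_j\Big\|_k\le\frac1{2M}\qquad\text{on }\Lambda .
\]
Consider finite sums $\bar u=\sum_i\alpha_i(t)\eta_i$, where the $\eta_i$ are quadrupoles and the $\alpha_i\in C_c^\infty(0,1)$ are supported in disjoint intervals. The $i$th term contributes the factor $\exp(-(\int\alpha_i)L_{\eta_i})$ to $\Phi_{\bar u}$. So we can choose $\bar u$ such that $\Phi_{\bar u}=g_j^{-1}$ on some open interval $I_j$ for each $j$, and $\Phi_{\bar u}(1)=\mathrm{Id}$. Take $\beta_j\in C_c^\infty(I_j)$ of integral one, and put
\[
h=\nu A\bar u+\sum_ja_j(\lambda)\beta_j(t)\zeta_j .
\]
The solution of \eqref{eq:lin} with $v_0=u_0$ then satisfies $v(1)=u_0+\sum_ja_jg_j\zeta_j$. By Lemma \ref{lem:scaling}, for small $\delta$ the force
\[
\delta^{-2}\big(\partial_t\bar u+B(\bar u)\big)(t/\delta)+\delta^{-1}h(t/\delta)
\]
solves the task with $\tau=\delta$. It has the required form by Lemma \ref{lem:quad}, since $B(\bar u)=\sum_i\alpha_i^2B(\eta_i)$.
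\end{proof}

We shall modify this force several times, using the following criterion.

\begin{remark}\label{rem:criterion}
Let $\xi$ solve the task, and let $\xi^n\in C(\Lambda;L^2(0,\tau;V^0))$ vanish on $[\tau',\tau]$ for all $n$. Suppose that, along any subsequence and whenever $\lambda_n\to\lambda$, the solution $u_n$ with data $\lambda_n$ and control $\xi^n(\lambda_n)$ exists on $[0,\tau]$ for large $n$ and tends to $u_\lambda$ in $C([\tau',\tau];L^4)$. By Lemma \ref{lem:wp}(b), $u_n(\tau)$ is bounded in $V^{k+1}$, so $u_n(\tau)\to u_\lambda(\tau)$ in $V^k$. Since $\Lambda$ is compact, $\xi^n$ solves the task for all large $n$.
\end{remark}

\subsection{An averaging lemma}

In the next lemma, no bound on $\dot s_n$ is assumed.

\begin{lemma}\label{lem:avg}
Let $\theta\in V^\infty$, and let $s_n\in C_c^\infty(0,\tau)$ tend to zero uniformly. Suppose that $\nu_n\to\nu>0$, $v_{0,n}\rightharpoonup v_0$ in $V^1$, and $g_n\rightharpoonup g$ in $L^2(0,\tau;V^0)$. Let $w_n$ be smooth divergence-free fields, and let $R_n,R$ be smooth matrix fields, such that $w_n\to0$ and $R_n\to R$ weakly-$*$ in $L^\infty(\T^3\times(0,\tau))$. Assume that
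\begin{equation}\label{eq:limit}
\partial_tv+\nu Av+B(v)=g-P\dv R,\qquad v(0)=v_0
\end{equation}
has a strong solution on $[0,\tau]$. Then so does, for large $n$, the problem
\begin{equation}\label{eq:osc}
\partial_tv_n+\nu_nAv_n+B(v_n)+L_{w_n}v_n+\dot s_nL_\theta v_n=g_n-P\dv R_n,\qquad v_n(0)=v_{0,n},
\end{equation}
and $v_n\to v$ in $C([0,\tau];L^4)$.
\end{lemma}

\begin{proof}
Put $K=\|v\|_{C([0,\tau];L^4)}+1$. For fixed $n$, the additional terms in \eqref{eq:osc} are linear with smooth coefficients. So a local strong solution exists and, as in Lemma \ref{lem:wp}(b), continues while its $L^4$ norm is bounded. Note that $v_{0,n}\to v_0$ in $L^4$. For large $n$, let $[0,\tau_n]\subset[0,\tau]$ be the largest interval on which $\|v_n\|_{L^4}\le K$. If $\tau_n<\tau$, then $\|v_n(\tau_n)\|_{L^4}=K$.

\paragraph{Step 1. Removing the large term.}
Let $\Psi_n(t)=e^{s_n(t)L_\theta}$ and $z_n=\Psi_nv_n$. Then $z_n(0)=v_{0,n}$ and
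\begin{equation}\label{eq:z}
\partial_tz_n+\nu Az_n=(\nu A-\nu_n\Psi_nA\Psi_n^{-1})z_n+\Psi_ng_n-\Psi_nP\dv T_n,
\end{equation}
where $T_n=v_n\otimes v_n+v_n\otimes w_n+w_n\otimes v_n+R_n$ is bounded in $L^\infty(0,\tau_n;L^2)$. Since $A$ commutes with $P\dv$, the commutator $L_\theta A-AL_\theta$ has order two and is bounded from $V^1$ to $V^{-1}$. Differentiating $e^{sL_\theta}Ae^{-sL_\theta}$ in $s$, we deduce that
\begin{equation}\label{eq:small}
\sup_t\|\nu A-\nu_n\Psi_nA\Psi_n^{-1}\|_{V^1\to V^{-1}}\to0 .
\end{equation}

\paragraph{Step 2. Compactness.}
Consider the heat equation $\partial_tz+\nu Az=g'+g''$ with data
\[
(z(0),g',g'')\in V^1\times L^2(0,\tau;V^0)\times L^{16}(0,\tau;V^{-1}).
\]
Its solution operator is bounded into $L^{16}(0,\tau;V^1)$, by maximal regularity in Hilbert spaces \cite{dS}. It is also bounded into $L^\infty(0,\tau;V^{4/5})$, because $\|e^{-\nu tA}\|_{V^{-1}\to V^{4/5}}\le Ct^{-9/10}$ and $\frac9{10}\cdot\frac{16}{15}<1$. The time derivative is bounded in $L^2(0,\tau;V^{-1})$. By the Aubin--Lions--Simon lemma \cite{Si}, the operator is compact into $C([0,\tau];V^{3/4})$.

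Extend the right-hand side of \eqref{eq:z} by zero for $t>\tau_n$, and extend $z_n$ as the solution of the heat equation. By \eqref{eq:small},
\[
\|z_n\|_{L^{16}(0,\tau;V^1)}\le C+o(1)\|z_n\|_{L^{16}(0,\tau;V^1)}.
\]
Hence $(z_n)$ is bounded in $L^{16}(0,\tau;V^1)$ and precompact in $C([0,\tau];V^{3/4})$.

\paragraph{Step 3. The limit.}
Take any subsequence along which $\tau_n\to\tau_*$ and $z_n\to z$ in $C([0,\tau];V^{3/4})$. Since $e^{sL_\theta}$ is strongly continuous and $V^{3/4}\subset L^4$, we have $\sup_{[0,\tau_n]}\|v_n-z\|_{L^4}\to0$. Thus $T_n\rightharpoonup z\otimes z+R$ in $L^2$ on compact subintervals of $[0,\tau_*)$. For smooth divergence-free test fields $\varphi$, we have $\Psi_n^*\varphi\to\varphi$ in $V^1$, uniformly in time. Passing to the limit in \eqref{eq:z}, we see that $z$ solves \eqref{eq:limit} on $[0,\tau_*]$. It belongs to the uniqueness class $L^{16}(0,\tau_*;V^1)\cap C([0,\tau_*];L^4)$, so $z=v$ there. Consequently
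\[
\|v_n(\tau_n)\|_{L^4}\to\|v(\tau_*)\|_{L^4}<K .
\]
So $\tau_n=\tau$ for large $n$, and the lemma follows.
\end{proof}

\subsection{Stresses produced by stationary flows}

By Gavrilov's theorem \cite{Ga}, there is a nonzero divergence-free field $G_0\in C_c^\infty(\R^3;\R^3)$ such that $(G_0\cdot\nabla)G_0$ is a gradient. We call a \emph{block} any divergence-free $G\in C_c^\infty((-\pi,\pi)^3;\R^3)$ such that $(G\cdot\nabla)G$ is a gradient. The pressure is constant near the boundary of the cube, so the periodization of a block is stationary. Let $\hat G(m)$ be its Fourier coefficients, and note that $\hat G(0)=0$. For $\sigma>0$, define the real symmetric matrix
\[
S(G,\sigma)=\frac12\sum_{m\in\Z^3}\frac{\hat G(m)\otimes\overline{\hat G(m)}}{\sigma^2+|m|^4}.
\]

\begin{lemma}\label{lem:blocks}
Every symmetric matrix is the sum of a multiple of the identity and a nonnegative combination of finitely many matrices $S(G,\sigma)$.
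\end{lemma}

\begin{proof}
Such sums form a convex cone. If the cone is not the whole space, there is a traceless symmetric matrix $J\ne0$ with $J:S(G,\sigma)\ge0$ for all $G$ and $\sigma$. For a signed permutation matrix $Q$, the block $QG(Q^\top\cdot)$ has the matrix $QS(G,\sigma)Q^\top$. The sum of these matrices over all such $Q$ is a multiple of the identity. Hence $J:S(G,\sigma)=0$ for all $G$ and $\sigma$.

Let $G$ be supported in $|y|<1/2$, and put $p_m=J\hat G(m)\cdot\overline{\hat G(m)}$. These numbers are real and even in $m$. For $1<|h|<2$, the field $G+G(\cdot-h)$ is also a block, and therefore
\[
\sum_m\frac{p_m\cos(m\cdot h)}{\sigma^2+|m|^4}=0\qquad\text{for all }\sigma>0 .
\]
The sum is meromorphic in $\sigma^2$, and its residues must vanish. So $\sum_{|m|^2=j}p_me^{im\cdot h}=0$ for each $j$ and all $h$ in an open set. Hence $p_m=0$ for every $m$.

Choose $\kappa\in\R^3\setminus\{0\}$ at which the Fourier transform of $G_0$ takes a value $c\ne0$. Then $c\cdot\kappa=0$. Given a large $m\in\Z^3$, put $r=|\kappa|/|m|$, and let $Q$ be any orthogonal matrix with $Q\kappa=rm$. The block $G(y)=QG_0(Q^\top y/r)$ is supported in $|y|<1/2$, and $\hat G(m)$ is a positive multiple of $Qc$. Thus $JQc\cdot\overline{Qc}=0$. Averaging over the rotations about $m$ gives $J:(I-m\otimes m/|m|^2)=0$, that is, $Jm\cdot m=0$. This holds for all large $m$, so $J=0$, a contradiction.
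\end{proof}

\subsection{Construction of the profile}

\begin{proposition}\label{prop:step}
Let $\Lambda$ be a task, $\theta$ a stationary field, and $D$ a ball disjoint from $\supp\theta$. For any $\alpha\in(0,1)$ and $\eps>0$, there are a stationary field $\theta'$ supported in $D$, with $\|\theta'\|_{C^{1,\alpha}}<\eps$, and $\gamma\in\cC(\Lambda,\tau)$ for some $\tau$, such that $\gamma\,(\theta+\theta')$ solves the task.
\end{proposition}

\begin{proof}
We start from the force given by Proposition \ref{prop:stress}.

\paragraph{Step 1. Separating the stresses.}
A compactly supported function $c$ is the difference of the squares of $(\varphi+c)/2$ and $(\varphi-c)/2$, where $\varphi$ is a cutoff equal to one on $\supp c$. We apply this in time and in space, and use Lemma \ref{lem:blocks}. Since $P\dv$ annihilates scalar multiples of the identity, the force takes the form
\begin{equation}\label{eq:stresses}
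-P\dv\sum_{j=1}^{j_0}b_j(\lambda,t)^2\rho_j(x)^2S(G_j,\sigma_j),\qquad b_j\in\cC(\Lambda,\tau),\quad\rho_j\in C_c^\infty(D).
\end{equation}
Fix $\tau'<\tau$ such that all $b_j$ vanish on $[\tau',\tau]$. Take $\varphi_1,\dots,\varphi_{j_0}\in C^\infty(\T)$ with disjoint supports and mean square one. If we replace each $\rho_j$ by $\rho_j(x)\varphi_j(nx_1)$, the new stress tends weakly-$*$ to the old one as $n\to\infty$. By Lemma \ref{lem:avg} with $s_n=0$ and $w_n=0$, and by Remark \ref{rem:criterion}, the task is still solved for large $n$. We may therefore assume that the $\rho_j$ have disjoint supports.

We now remove the terms of \eqref{eq:stresses} one at a time, adding a small field to $\theta$ each time. Suppose that the task is solved by
\[
\xi=\gamma\theta-P\dv\big(b^2\rho^2S(G,\sigma)+R'\big).
\]
Here $\gamma\in\cC(\Lambda,\tau)$ vanishes on $[\tau',\tau]$, the term to be removed is displayed, and $R'$ is the sum of the other remaining terms. The current field $\theta$ is stationary, and its support is disjoint from those of $\rho$ and of the other remaining $\rho_j$. At the start, $\gamma=0$.

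\paragraph{Step 2. The new profile and control.}
For $n\ge2$, put $a_n=n^{-2}\log n$, $\mu=\nu\sigma n^2$, and
\[
\theta_n(x)=\sum_{m\in\Z^3}\rho\Big(\frac{2\pi m}{n}\Big)G(nx-2\pi m),\qquad
s_n(\lambda,t)=-\frac{b(\lambda,t)\cos\mu t}{\nu\sigma^2\log n}.
\]
The field $\theta_n$ is stationary, and its support lies within distance $C/n$ of $\supp\rho$. For large $n$, this support is contained in $D$ and stays at a fixed positive distance from the supports of $\theta$ and of the other remaining $\rho_j$. So $\theta+a_n\theta_n$ is stationary. Moreover,
\[
\|a_n\theta_n\|_{C^{1,\alpha}}\le Cn^{\alpha-1}\log n\to0,
\]
and $s_n\in\cC(\Lambda,\tau)$ tends to zero uniformly. To finish the proof, it suffices to show that
\[
\xi^n=(\gamma+\ddot s_n)(\theta+a_n\theta_n)-P\dv R'
\]
solves the task for large $n$. We use Remark \ref{rem:criterion}. Let $\lambda_n\to\lambda$. In the formulas below that involve $n$, the quantities $\nu,\mu,b,\gamma,f,R'$ are evaluated at $\lambda_n$.

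\paragraph{Step 3. The viscous response of the lattice.}
We have
\[
a_n\ddot s_n=\nu n^2\re(\beta_ne^{i\mu t}),\qquad \beta_n=b-2i\mu^{-1}\dot b-\mu^{-2}\ddot b .
\]
Define $H_n=n^2(i\sigma n^2+A)^{-1}\theta_n$ and $W_n=\re(\beta_ne^{i\mu t}H_n)$. Then $W_n$ is divergence-free, and
\begin{equation}\label{eq:W}
\partial_tW_n+\nu AW_n=a_n\ddot s_n\theta_n+\re(\dot\beta_ne^{i\mu t}H_n).
\end{equation}
The resolvent is given by
\[
H_n(x)=\int_{\R^3}\frac{e^{-\sqrt{i\sigma}\,|y|}}{4\pi|y|}\,\theta_n(x-y/n)\,dy,\qquad\re\sqrt{i\sigma}>0 .
\]
This formula has two consequences. First, $|H_n|+|\nabla H_n|\le Ce^{-cn}$ on $\supp\theta$. As $\dot s_n=O(n^2)$, it follows that
\begin{equation}\label{eq:far}
\dot s_nL_\theta W_n\to0\quad\text{in }C([0,\tau];V^0).
\end{equation}
Second, let $G^{\rm per}$ be the periodization of $G$, and let $H=(i\sigma+A)^{-1}G^{\rm per}$. Since $\theta_n(x)=\rho(x)G^{\rm per}(nx)+O(1/n)$, we have $H_n(x)=\rho(x)H(nx)+O(1/n)$ uniformly. Now $[H]=0$ and $\frac12\re[H\otimes\overline H]=S(G,\sigma)$. Hence, weakly-$*$ in $L^\infty$,
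\begin{equation}\label{eq:weak}
W_n\to0,\qquad\re(\dot\beta_ne^{i\mu t}H_n)\to0,\qquad W_n\otimes W_n\to b(\lambda,\cdot)^2\rho^2S(G,\sigma).
\end{equation}

\paragraph{Step 4. Passing to the limit.}
The function $\psi(s)=-\nu\int_0^se^{-s'L_\theta}A\theta\,ds'$ satisfies $\psi'+L_\theta\psi=-\nu A\theta$. Also, $\psi(s_n)\to0$ in $V^\infty$, uniformly in time. We seek the solution with control $\xi^n$ in the form
\[
u_n=\dot s_n\theta+w_n+v_n,\qquad w_n=\psi(s_n)+W_n .
\]
Using $B(\theta)=0$, the equation for $\psi$, and \eqref{eq:W}, we find that $u_n$ solves \eqref{eq:P} if and only if $v_n$ solves \eqref{eq:osc} with
\begin{align*}
R_n&=w_n\otimes w_n+R',\\
g_n&=f+\gamma(\theta+a_n\theta_n)-\nu A\psi(s_n)-\re(\dot\beta_ne^{i\mu t}H_n)-\dot s_nL_\theta W_n .
\end{align*}
By \eqref{eq:far} and \eqref{eq:weak}, Lemma \ref{lem:avg} applies, and its limit equation is \eqref{eq:P} with data $\lambda$ and control $\xi(\lambda)$. Since $u_n=v_n$ at $t=0$ and on $[\tau',\tau]$, the hypothesis of Remark \ref{rem:criterion} holds.
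\end{proof}

\begin{theorem}\label{thm:3d}
There is a divergence-free field $\vartheta$ of zero average, compactly supported in $\omega$, of class $C^{1,\alpha}$ for all $\alpha<1$, and smooth away from one point, such that every task $\Lambda$ is solved by $\gamma\vartheta$ for some $\tau$ and some $\gamma\in\cC(\Lambda,\tau)$. The terminal state is a continuous function $\Lambda\to V^k$.
\end{theorem}

\begin{proof}
Enumerate the tasks. Inside a closed ball contained in $\omega$, choose balls $D^1,D^2,\dots$ with disjoint closures that converge to a point. Starting from $\theta^0=0$, apply Proposition \ref{prop:step} repeatedly. It gives stationary fields $\theta^j$, with $\theta^j-\theta^{j-1}$ supported in $D^j$, and controls $\gamma^j$ such that $\gamma^j\theta^j$ solves the $j$th task.

By Lemma \ref{lem:avg} with $s_n,w_n,R_n$ equal to zero, and by Remark \ref{rem:criterion}, there is $\eps_j>0$ such that $\gamma^j\theta$ solves the $j$th task whenever $\theta\in V^0$ and $\|\theta-\theta^j\|_0\le\eps_j$. At the $j$th step we require
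\[
\|\theta^j-\theta^{j-1}\|_{C^{1,j/(j+1)}}\le2^{-j}\min\{1,\eps_1,\dots,\eps_{j-1}\}.
\]
Then $\theta^j$ converges in every $C^{1,\alpha}$, $\alpha<1$, and the limit $\vartheta$ satisfies $\|\vartheta-\theta^j\|_0\le\eps_j$ for all $j$. It is smooth away from the limit point of the balls. Its average is zero because it is divergence-free and supported in a ball. The continuity of the terminal state follows from Lemma \ref{lem:avg} and Remark \ref{rem:criterion} with $\xi^n=\xi$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We prove both theorems together. For Theorem \ref{thm:main}, the profile is given by \eqref{eq:theta} or by Theorem \ref{thm:3d}, and we put
\[
Z=V_0^k,\qquad m(t)=[u_0]+\int_0^t[f(s)]\,ds .
\]
For Theorem \ref{thm:two}, we use \cite[Theorem A.1]{NR}. It states that, under our assumption on $\Omega$, there are two smooth curl-free fields supported in $\Omega$ with linearly independent averages. Suitable linear combinations $\Gamma_1,\Gamma_2$ of them satisfy $P\Gamma_i=e_i$. Choose the origin and $r\le1/2$ so that $\overline{D(0,r)}\subset\Omega$, and put
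\[
\vartheta_1=\Gamma_1+U_{0,r},\qquad\vartheta_2=\Gamma_2,\qquad Z=V^k,\qquad m=0 .
\]
A single profile cannot suffice in Theorem \ref{thm:two}, by \eqref{eq:mean}. In both settings, $u_1\in m(T)+Z$, and every controlled solution satisfies $u(t)\in m(t)+Z$ whenever $u(t)\in V^k$.

\subsection{Controllability in small time}

\begin{proposition}\label{prop:fast}
Let $t\ge0$, $v\in V^k$, and $\eps>0$. Let $\Lambda$ be a compact metric space, and let $v_1\colon\Lambda\to v+Z$ be continuous. There are $\tau\in(0,\eps)$ and, for each $\lambda$, controls in $C_c^\infty(t,t+\tau)$ that steer $v$ to a state within distance $\eps$ of $v_1(\lambda)$ in $V^k$. This state depends continuously on $\lambda$ in $V^k$.
\end{proposition}

\begin{proof}
Let $d=2$. By Theorems \ref{thm:sat} and \ref{thm:planar}, the space $\cF$ of Section \ref{sec:instant} contains $Z\cap V^\infty$. The Fourier series of $v_1(\lambda)-v$ converges in $V^k$ uniformly in $\lambda$. Therefore $(t,v)\reach(t,v_1)$. The continuity follows from Lemma \ref{lem:wp}(a).

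Let $d=3$. First let the fluid evolve without control until a time $t'>t$ close to $t$. By Lemma \ref{lem:wp}(b), it reaches a state $v'\in V^{k+1}$. Let $v_1'(\lambda)$ be a high-order Fourier truncation of $v_1(\lambda)$ plus the small constant $[v']-[v]$. For large $M$, the map
\[
\lambda\mapsto\big(\nu,f(t'+\cdot),v',v_1'(\lambda)\big)
\]
is continuous from $\Lambda$ to $\Lambda_{k,M}$. It remains to apply Theorem \ref{thm:3d}.
\end{proof}

\subsection{Conclusion of the main theorems}

\paragraph{Step 1. A family of targets.}
Choose a finite-dimensional subspace $Y\subset Z$ that $\Pi$ maps bijectively onto $\Pi Z$. Define $Q=(\Pi|_Y)^{-1}\Pi\colon Z\to Y$, and put
\[
\Lambda=\{y\in Y:\ \|y\|_k\le\eps/2\},\qquad\eps'=\frac{\eps}{2+2\|Q\|}.
\]
By Lemma \ref{lem:wp}(a) and compactness, there is $\kappa\in(0,T)$ with the following property. Let $y\in\Lambda$ and $t,t'\in[T-\kappa,T]$. Then an uncontrolled solution that starts at time $t'$ within distance $\kappa$ of $u_1+y+m(t)-m(T)$ in $V^k$ exists until time $T$, and it ends at distance less than $\eps'$ from $u_1+y$.

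\paragraph{Step 2. Waiting.}
There is $\tau_0>0$ such that uncontrolled solutions exist for the time $\tau_0$ whenever they start, at any time, from a state of $V^k$ norm at most $1+\max|m|$. We alternate between two phases. In the first, we use Proposition \ref{prop:fast} to steer the current state $u(t)$ to within distance $1$ of the constant field $m(t)$, in time less than $\kappa/2$. In the second, we switch the control off for the time $\tau_0$. After finitely many phases, shortening the last uncontrolled one if necessary, we reach a time $t_1\in[T-\kappa,T-\kappa/2]$ with $u(t_1)\in V^k$.

\paragraph{Step 3. Reaching the target.}
Apply Proposition \ref{prop:fast} at time $t_1$, with accuracy $\kappa/2$ and the targets $u_1+y+m(t_1)-m(T)$, $y\in\Lambda$. Then switch the control off until time $T$. By Step 1, the terminal states are
\[
u^y(T)=u_1+y+e(y),
\]
where $e\colon\Lambda\to Z$ is continuous and $\|e(y)\|_k<\eps'$. The map $y\mapsto-Qe(y)$ sends $\Lambda$ into itself, so it has a fixed point $y$ by Brouwer's theorem. For this $y$ we have $Q(y+e(y))=0$, and therefore $\Pi u^y(T)=\Pi u_1$. Moreover,
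\[
\|u^y(T)-u_1\|_k<\eps/2+\eps'\le\eps .
\]
The control consists of finitely many smooth pieces with compact supports in $(0,T)$. This proves \eqref{eq:goal}, and with it Theorems \ref{thm:main} and \ref{thm:two}.\qed

\begin{thebibliography}{99}
\small

\bibitem{Ag} A. A. Agrachev, Some open problems, in \emph{Geometric Control Theory and Sub-Riemannian Geometry}, Springer, 2014, 1--13; arXiv:1304.2590.

\bibitem{AS05} A. A. Agrachev and A. V. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005), 108--152.

\bibitem{AS06} A. A. Agrachev and A. V. Sarychev, Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing, \emph{Comm. Math. Phys.} 265 (2006), 673--697.

\bibitem{BDP} Buffe, Duca, and Parada, Global approximate controllability for the Navier--Stokes equations with finite-dimensional localized forces, arXiv:2612.24546.

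\bibitem{CoF} P. Constantin and C. Foias, \emph{Navier--Stokes Equations}, University of Chicago Press, 1988.

\bibitem{Co} J.-M. Coron, On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions, \emph{ESAIM Control Optim. Calc. Var.} 1 (1996), 35--75.

\bibitem{CF} J.-M. Coron and A. V. Fursikov, Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary, \emph{Russian J. Math. Phys.} 4 (1996), 429--448.

\bibitem{CrF} N. Crouseilles and E. Faou, Quasi-periodic solutions of the 2D Euler equation, \emph{Asymptot. Anal.} 81 (2013), 31--34.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013), 377--407.

\bibitem{dS} L. de Simon, Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine, \emph{Rend. Sem. Mat. Univ. Padova} 34 (1964), 205--223.

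\bibitem{EFR} A. Enciso, A. J. Fern\'andez, and D. Ruiz, Uniformly rotating Euler flows with compactly supported velocity, arXiv:2511.12293.

\bibitem{EPT} A. Enciso, D. Peralta-Salas, and F. Torres de Lizaur, Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher, arXiv:2209.09812.

\bibitem{Ga} A. V. Gavrilov, A steady Euler flow with compact support, \emph{Geom. Funct. Anal.} 29 (2019), 190--197.

\bibitem{GHM} N. E. Glatt-Holtz, D. P. Herzog, and J. C. Mattingly, Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations, \emph{Ann. PDE} 4 (2018); arXiv:1706.01997.

\bibitem{MHD} \emph{Global approximate controllability of two-dimensional MHD by two localized controls in the velocity equation}, preprint, arXiv:2612.34259.

\bibitem{HHLZ} F. Huang, J. Huang, Z. Liu, and Y. Zhuo, Optimal numbers of actuators and outputs for semiglobal stabilization of the three-dimensional Navier--Stokes equations, arXiv:2612.44243.

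\bibitem{HLZZ} F. Huang, Z. Liu, P. Zhang, and Y. Zhuo, Global controllability of the Navier--Stokes equations with a scalar control, arXiv:2612.48905.

\bibitem{Ka} T. Kato, Quasi-linear equations of evolution, with applications to partial differential equations, in Lecture Notes in Math. 448, Springer, 1975, 25--70.

\bibitem{LLWZ} Liao, L\"u, Wang, and Zhang, Small time global controllability of Navier--Stokes equations, arXiv:2612.24492.

\bibitem{Ne} V. Nersesyan, A proof of approximate controllability of the 3D Navier--Stokes system via a linear test, \emph{SIAM J. Control Optim.} 59 (2021); arXiv:2009.05449.

\bibitem{NR} V. Nersesyan and M. Rissel, Localized and degenerate controls for the incompressible Navier--Stokes system, arXiv:2212.01221.

\bibitem{Ni} H. Nersisyan, Controllability of 3D incompressible Euler equations by a finite-dimensional external force, \emph{ESAIM Control Optim. Calc. Var.} 16 (2010), 677--694.

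\bibitem{Ri} M. Rissel, Controllability of Boussinesq flows driven by finite-dimensional and physically localized forces, arXiv:2506.19764.

\bibitem{RRS} J. C. Robinson, J. L. Rodrigo, and W. Sadowski, \emph{The Three-Dimensional Navier--Stokes Equations}, Cambridge University Press, 2016.

\bibitem{Sh06} A. Shirikyan, Approximate controllability of three-dimensional Navier--Stokes equations, \emph{Comm. Math. Phys.} 266 (2006), 123--151.

\bibitem{Sh07} A. Shirikyan, Exact controllability in projections for three-dimensional Navier--Stokes equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 24 (2007), 521--537.

\bibitem{Si} J. Simon, Compact sets in the space $L^p(0,T;B)$, \emph{Ann. Mat. Pura Appl.} 146 (1987), 65--96.

\end{thebibliography}

\end{document}
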